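\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\sC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hyp}{\mathsf H}
\newcommand{\ep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\err}{err}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The variance of the graph distance in the infinite cluster of percolation is polynomially sublinear}
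\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For supercritical bond percolation on $\Z^d$, $d\ge2$, we show that the graph distance in the infinite cluster between two points at distance $n$ has variance at most $Cn^{1-2\ep}$, and that it lies within $n^{1/2-\ep}$ of the value given by the time constant with overwhelming probability. The exponent $\ep>0$ depends only on $d$. The best previous bound on the variance was Dembin's $Cn/\log n$. The same estimates hold in first passage percolation for every law $G$ with $G(\{0\})<p_c<G([0,\infty))$, in every direction, with no assumption on moments or on the limit shape. This answers a question of Kesten.
\end{abstract}

\section{Introduction}

\textbf{Percolation.} Fix $d\ge2$ and declare each nearest-neighbour edge of $\Z^d$ open with probability $p$, independently of the others. Above the critical parameter $p_c$, the open edges almost surely form exactly one infinite cluster $\sC_p$. We write $\cD^{\sC_p}$ for its graph distance. A given site $x$ may fail to belong to $\sC_p$, so we follow Cerf and Th\'eret \cite{CT} and replace it by the site $\widetilde x$ of $\sC_p$ that is nearest in the $\ell^\infty$ norm. Ties are broken by a fixed translation-invariant rule.

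\medskip
\textbf{First passage percolation.} More generally, give the edges i.i.d.\ weights $t_e$ with a law $G$ on $[0,\infty]$. Let $T(\pi)$ be the total weight of a path $\pi$, and let $T(x,y)$ be the infimum of $T(\pi)$ over the paths from $x$ to $y$. We assume that
\begin{equation}\label{eq:G}
G(\{0\})<p_c<G([0,\infty)).
\end{equation}
Fix a finite $m$ with $G([0,m])>p_c$. Let $\sC^m$ be the infinite cluster of the edges of weight at most $m$, and define $\widetilde x$ with respect to $\sC^m$. The time constant
\[\mu(x)=\lim_{n\to\infty}\frac1n\E\, T(\widetilde0,\widetilde{nx})\]
exists by subadditivity and extends to a norm on $\R^d$ \cite{CT}. The graph distance corresponds to $G=p\delta_1+(1-p)\delta_\infty$, and in that case we write $\mu_p$.

\medskip
\textbf{Fluctuations of the travel time.} The variance of the travel time over a distance $n$ is expected to be at most a power of $n$ smaller than one. In the plane the predicted power is $2/3$ \cite{KPZ}. Kesten \cite{K93} proved the bound $Cn$ and asked whether it could be lowered by a power of $n$. Benjamini, Kalai and Schramm \cite{BKS} obtained $Cn/\log n$ for weights taking two values, and this was extended to wide classes of laws in \cite{BR,DHS}. Dembin \cite{Dem} proved the same bound for the graph distance, where the weights have no moment, and suggested that it should hold for general laws with infinite values. Can and Nguyen \cite{CN} then proved exponential concentration of the graph distance on the scale $\sqrt{n/\log n}$. For the gap between the mean and the time constant, Alexander \cite{A97} gave the bound $C\sqrt n\log n$ under an exponential moment.

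A power saving was first obtained by Basu, Sidoravicius and Sly \cite{BSS}, for rotationally invariant models in the continuous plane. Armstrong and Bou-Rabee \cite{AB} gave a simpler proof, valid in all dimensions. They also describe a companion result on $\Z^d$, for the directions in which $\mu$ satisfies a nondegenerate $C^{2,\alpha}$ condition. As they point out, this condition is not known for any law, so that Kesten's question has remained open. We answer it without any information on $\mu$.

\begin{thm}\label{thm:main}
There exists $\ep>0$, depending only on $d$, with the following property. For every $p>p_c$ there is a constant $C$ such that, for all $x\in\Z^d$,
\[\Var\big(\cD^{\sC_p}(\widetilde0,\widetilde x)\big)\le C|x|_1^{1-2\ep},\qquad
\Prb\Big(\big|\cD^{\sC_p}(\widetilde0,\widetilde x)-\mu_p(x)\big|\ge|x|_1^{1/2-\ep}\Big)\le Ce^{-|x|_1^{\ep}}.\]
\end{thm}

This is a special case of the following theorem.

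\begin{thm}\label{thm:general}
There exists $\ep>0$, depending only on $d$, such that for every $G$ satisfying \eqref{eq:G} and every admissible $m$ there is a constant $C$ for which, for all $x\in\Z^d$,
\[\E\big[(T(\widetilde0,\widetilde x)-\mu(x))^2\big]\le C|x|_1^{1-2\ep},\qquad
\Prb\Big(\big|T(\widetilde0,\widetilde x)-\mu(x)\big|\ge|x|_1^{1/2-\ep}\Big)\le Ce^{-|x|_1^{\ep}}.\]
If moreover the minimum of $2d$ independent weights has a finite second moment, then the first bound also holds for $T(0,x)$.
\end{thm}

The last moment condition is necessary for $T(0,x)$ to have a finite second moment. We reduce Theorem \ref{thm:general} to bounded weights by truncation, as in \cite{CN}. The truncation level grows with $x$, so the key result must have an exponent that does not depend on the law and a constant that is explicit.

\begin{thm}\label{thm:key}
There exist $\beta<1/2$ and $C$, depending only on $d$, with the following property. Let $K\ge1$, let $G$ be a law on $[0,K]$ with $\mu(\mathbf e_1)=1$, and suppose that
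\begin{equation}\label{eq:apriori}
\forall x\in\Z^d\setminus\{0\}\quad\forall s\ge0\qquad \Prb\big(|T(0,x)-\E T(0,x)|\ge s\big)\le2\exp\Big(-\frac{s^2}{K^2|x|_1}\Big).
\end{equation}
Then, for all $x\in\Z^d\setminus\{0\}$,
\[\E\exp\Big(\frac{|T(0,x)-\mu(x)|}{CK^{14}|x|_1^\beta}\Big)\le2 .\]
\end{thm}

We begin with the strategy of \cite{BSS,AB}. It is an induction on scales. Suppose that the fluctuations at scale $r$ have size $\sigma$. One cuts a journey of length $Mr$ into $M$ slabs and shows that resampling one slab changes the travel time by $O(\sigma)$. This bounds the variance by $CM\sigma^2$, and any improvement to $o(M)\sigma^2$ can be iterated into a power saving. In \cite{AB} the improvement is a factor $\log M$, obtained by applying the averaging trick of \cite{BKS} to blocks. From \cite{AB} we take this idea, the form of the induction hypothesis, the use of chaining, and the interpolation that closes the induction.

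Curvature enters these proofs through the influence of a slab. If the unit ball of $\mu$ has flat faces and corners, the geodesic may travel along the boundary of the cone of cheap directions. When a slab is resampled, there may then be no cheap detour that returns to the old geodesic. Our main idea is not to return to it. We cut space along a hyperplane, pull the two halves apart by a vector lying well inside the cone, and fill the gap with new weights. This preserves the law of the environment and makes room for a detour. It gives only a one-sided comparison of travel times, but for a well-chosen endpoint the two expectations almost agree, and the comparison becomes two-sided. A very thin gap bounds the influence of a slab by $\sigma(\log M)^{2/3}$ in $L^4$. A gap as wide as a slab bounds it by $\sigma\log\log M$ in $L^1$, on average. Interpolating, we lose about $(\log M)^{8/9}$ in the variance, which is less than the gain $\log M$. The blocks are modelled on the caps of the unit ball of $\mu$, whatever their shape, and the mean is controlled by Alexander's convex hull method \cite{A97}.

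\begin{rk}
The exponent $\ep$ given by the proof is extremely small. We do not approach the conjectured bound $n^{2/3}$ in dimension two.
\end{rk}

Section \ref{sec:back} gathers the tools from percolation, concentration and first passage percolation. Section \ref{sec:proofs} contains the proofs of the three theorems.

\section{Background}\label{sec:back}

\subsection{Background on percolation}

Let $\Lambda_n=[-n,n]^d\cap\Z^d$. Diameters in this subsection refer to the $\ell^\infty$ norm. The first two estimates below are in the form recalled in \cite[Section 2.1]{Dem}, and the second is due to Antal and Pisztora \cite{AP}. The third is \cite[Theorem 7.61 and Lemma 7.104]{Gr}.

\begin{thm}\label{thm:perc}
Let $p>p_c$. There are $C,c>0$ such that:
\begin{enumerate}
\item[(i)] $\Prb(\sC_p\cap\Lambda_n=\emptyset)\le Ce^{-cn}$ for all $n$;
\item[(ii)] $\Prb(n\le\cD^{\sC_p}(x,y)<\infty)\le Ce^{-cn}$ for all $n\ge C|x-y|_1$;
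\item[(iii)] with probability tending to $1$ as $n\to\infty$, all the open paths in $\Lambda_{5n}$ of diameter at least $n$ are connected to each other inside $\Lambda_{5n}$.
\end{enumerate}
\end{thm}

\begin{thm}[Kesten, Proposition 5.8 in \cite{K86}]\label{thm:kesten}
If $G(\{0\})<p_c$, there are $a\in(0,1)$ and $C,c>0$ such that, for all $n$, the probability that some self-avoiding path $\pi$ from $0$ has at least $n$ edges and $T(\pi)<an$ is at most $Ce^{-cn}$.
\end{thm}

The next lemma is a standard renormalization; compare \cite{CT}.

\begin{lem}\label{lem:avoid}
Assume \eqref{eq:G}. If $m'$ is large enough, the probability that some path of edges of finite weight joins $0$ to the complement of $\Lambda_\rho$ while avoiding $\sC^{m'}$ is at most $Ce^{-c\rho}$.
\end{lem}

\begin{proof}
Call an edge open if its weight is finite. Call $z\in\Z^d$ good if some open path joins $nz+\Lambda_n$ to the complement of $nz+\Lambda_{2n}$, the event of Theorem \ref{thm:perc}(iii) holds in $nz+\Lambda_{5n}$, and no edge of this last box has its weight in $(m',\infty)$. If $n$ and then $m'$ are large, the good sites dominate a Bernoulli site percolation of parameter as close to $1$ as we wish \cite{LSS}. The long open paths of two neighbouring good sites are connected. Hence, if $z$ lies in an infinite cluster of good sites, every open path of diameter at least $n$ in $nz+\Lambda_{5n}$ meets $\sC^{m'}$. By a Peierls argument, except with probability $Ce^{-c\rho}$, every path from $0$ to the complement of $\Lambda_\rho$ visits $nz+\Lambda_n$ for such a $z$.
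\end{proof}

\subsection{Concentration inequalities}

We write $\|X\|_q$ for the $L^q$ norm and $\|X\|_\psi=\inf\{s>0:\E e^{|X|/s}\le2\}$. The latter is a norm, it dominates each $\|X\|_q$ up to a constant, and $\|\max_{i\le k}|X_i|\|_\psi\le C\log(2k)\max_i\|X_i\|_\psi$.

Let $F$ be a function of a family $\omega$ of independent variables and let $S$ be a set of indices. We denote by $\E_S$ the integration over the variables in $S$, and by $\omega^S$ the family in which they have been resampled. Set $\Delta_SF=F-\E_SF$. By Jensen's inequality and symmetry,
\begin{equation}\label{eq:resample}
\|\Delta_SF\|_q\le2\big\|(F(\omega^S)-F(\omega))_+\big\|_q .
\end{equation}

The following variant of the inequality of Falik and Samorodnitsky \cite{FS} (see also \cite{BR}) needs no logarithmic Sobolev inequality for the individual variables. Fourth moments of the influences play that role, in the spirit of global hypercontractivity \cite{KLLM}.

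\begin{lem}\label{lem:twoscale}
Let $F\in L^4$ be a function of finitely many independent variables, and let $\mathcal S$ and $\mathcal Q$ be two partitions of the index set. For all $\alpha>0$ and $\lambda\ge e^2$,
\[\Var(F)\le\frac C{\log\lambda}\sum_{S\in\mathcal S}\Big(\|\Delta_SF\|_2^2+\frac{\|\Delta_SF\|_4^4}{\alpha^2}\Big)+\sqrt\lambda\sum_{Q\in\mathcal Q}\big(\alpha+\|\Delta_QF\|_2\big)\|\Delta_QF\|_1,\]
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $V\in L^4$ and $X=V^2+\alpha^2$. Recall that $\Ent(X)=\E[X\log(X/\E X)]$, and use the subscript $S$ when only the variables in $S$ are integrated. Since $V^2-(\E_SV)^2=2(\E_SV)\Delta_SV+(\Delta_SV)^2$ and $\E_SX\ge(\E_SV)^2+\alpha^2$, we have
\[\Ent_S(X)\le\frac{\Var_S(X)}{\E_SX}\le8\,\E_S(\Delta_SV)^2+2\alpha^{-2}\,\E_S(\Delta_SV)^4 .\]
By tensorization, $\Ent(X)\le\sum_S\E\Ent_S(X)$. On the other hand $\Ent(X)$ is the expectation of $X\log(X/\E X)-X+\E X$. This quantity is nonnegative, and it is at least $\frac12X\log\lambda$ when $X\ge\lambda\E X$. When $X<\lambda\E X$, we have $V^2\le\sqrt\lambda(\alpha+\|V\|_2)|V|$. Therefore
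\begin{equation}\label{eq:oneV}
\E V^2\le\frac{16}{\log\lambda}\sum_S\big(\|\Delta_SV\|_2^2+\alpha^{-2}\|\Delta_SV\|_4^4\big)+\sqrt\lambda(\alpha+\|V\|_2)\|V\|_1 .
\end{equation}
Reveal the sets $Q$ one after the other, and let $V_Q$ be the martingale increments of $F$. Each $V_Q$ is a conditional expectation of $\Delta_QF$, so $\|V_Q\|_q\le\|\Delta_QF\|_q$. The operators $\E_S$ commute, so the $\Delta_SV_Q$ are the martingale increments of $\Delta_SF$. Thus $\sum_Q\|\Delta_SV_Q\|_2^2=\|\Delta_SF\|_2^2$, and $\sum_Q\|\Delta_SV_Q\|_4^4\le C\|\Delta_SF\|_4^4$ by Burkholder's inequality. It remains to sum \eqref{eq:oneV} over $V=V_Q$.
\end{proof}

We also use a known form of the van den Berg--Kesten inequality (see \cite{K86,A93}).

\begin{lem}\label{lem:BK}
Let $\Pi_1,\dots,\Pi_k$ be sets of self-avoiding paths and let $c_j:\Pi_j\to\R$ be deterministic. Then
\[\E\sup\prod_{j=1}^ke^{\lambda(c_j(\pi_j)-T(\pi_j))}\le\prod_{j=1}^k\E\sup_{\pi\in\Pi_j}e^{\lambda(c_j(\pi)-T(\pi))}\qquad(\lambda>0),\]
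where the first supremum is over the edge-disjoint families $(\pi_j)\in\prod_j\Pi_j$.
\end{lem}

\begin{proof}
By monotone convergence we may take the $\Pi_j$ finite. Given all the weights but $t_e$, the first supremum has the form $\max(b_0,\max_jb_je^{-\lambda t_e})$, where $b_j\ge0$ accounts for the families in which $\pi_j$ uses $e$. Its expectation does not decrease if each index $j$ receives its own independent copy of $t_e$. We do this for each edge in turn, and then drop the disjointness.
\end{proof}

\subsection{Background on the time constant}\label{sec:tc}

In this subsection $G$ satisfies the assumptions of Theorem \ref{thm:key}. By convexity and symmetry, $|y|_\infty\le\mu(y)\le|y|_1$. Geodesics exist almost surely, and we take them self-avoiding and chosen by a fixed rule. Let $\cH$ be the set of linear forms $h$ with $\max_{\mu(y)\le1}h(y)=1$, and put
\[T_h(u,v)=T(u,v)-h(v-u).\]
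By subadditivity, $\E T_h(0,y)\ge(\mu-h)(y)\ge0$ for $y\in\Z^d$. The two lemmas below are a version of the method of Alexander \cite{A97}.

Let $\|\cdot\|$ be a Euclidean norm on $\R^d$. The \emph{$L$-pieces} of a path are obtained by cutting it at its first vertex at distance at least $L$ from its start, and repeating with the rest. The last piece may be incomplete. A tiling of $\R^d$ by congruent half-open cubes, in an orthonormal frame of $\|\cdot\|$, is called a tiling by \emph{cells}.

\begin{lem}\label{lem:skeleton}
There is $C_0=C_0(d)$ with the following property. Suppose that the edges have length at most $\delta\le L$, and tile $\R^d$ by cells of diameter $\delta$. For a linear form $g$, a number $\lambda>0$ and two cells $P,P'$, let
\[\phi(P,P')=\E\sup\big\{e^{-\lambda(T(u,v)-g(v-u))}:u\in P\cap\Z^d,\ v\in P'\cap\Z^d\big\}.\]
Call $(P,P')$ a step if some such $u,v$ satisfy $L\le\|v-u\|\le L+\delta$. Suppose that $\phi\le(\delta/C_0L)^d$ for all steps, and let $B$ bound $\phi$ on the pairs of cells at distance at most $L$. Then
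\[\forall x\in\Z^d\qquad\E e^{-\lambda(T(0,x)-g(x))}\le4B\,2^{-\|x\|/2L}.\]
In particular, the assumption on the steps cannot hold when $g\in\cH$.
\end{lem}

\begin{proof}
The geodesic from $0$ to $x$ has $k\ge\|x\|/2L-1$ complete $L$-pieces. Choose $C_0$ so that each cell begins at most $\frac12(C_0L/\delta)^d$ steps. We sum over $k$ and over the cells of the cut points. By Lemma \ref{lem:BK}, each value of $k$ contributes at most $2^{-k}B$, which proves the bound. A finite $B$ always exists since $T\ge0$. By Jensen's inequality, $\E T(0,x)-g(x)$ then grows linearly in $\|x\|$. This is impossible for $g\in\cH$, in a direction where $g=\mu$.
\end{proof}

\begin{lem}\label{lem:dual}
Let $0<2s\le n\le n'$. Suppose that for every $h\in\cH$ there is $y\in\Z^d$ with $n\le\mu(y)\le n'$ and $\E[T_h(0,y)_+]\le s$. Then, for all $x\in\Z^d$,
\[\E|T(0,x)-\mu(x)|\le\frac{8s\mu(x)}n+2\max_{x'\in\Z^d,\ \mu(x')\le(d+1)n'}\E|T(0,x')-\mu(x')| .\]
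\end{lem}

\begin{proof}
Each such $y$ satisfies $\E(T(0,y)-\mu(y))_+\le s$ and $h(y)\ge(1-s/n)\mu(y)$. So the convex hull of the finitely many points $y/\mu(y)$ contains $\{\mu\le1-s/n\}$. By Carath\'eodory's theorem, $x=\sum_{i=0}^dc_iy_i$ with $c_i\ge0$ and
\[\sum_ic_i\mu(y_i)=\frac{\mu(x)}{1-s/n}\le\mu(x)+\frac{2s\mu(x)}n .\]
In particular $\sum_ic_i\le2\mu(x)/n$. Go from $0$ to $x$ by making $\lfloor c_i\rfloor$ jumps equal to $y_i$ for each $i$, and a last jump $x'=\sum_i(c_i-\lfloor c_i\rfloor)y_i\in\Z^d$. The $\mu$-lengths of these jumps add up to at most $\sum_ic_i\mu(y_i)$. Hence
\[\E(T(0,x)-\mu(x))_+\le4s\mu(x)/n+\E|T(0,x')-\mu(x')| .\]
Since $\E T(0,x)\ge\mu(x)$, the negative part has a smaller mean than the positive part.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:general}}

In this subsection constants may depend on $G$ and $m$. Let $T^K$ and $\mu^K$ be the travel time and the time constant for the weights $\min(t_e,K)$. Theorem \ref{thm:key} is used through the first of the following lemmas.

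\begin{lem}\label{lem:trunc}
For all $K\ge1$ and $x\in\Z^d$, we have $\|T^K(0,x)-\mu^K(x)\|_\psi\le CK^{22}|x|_1^\beta$.
\end{lem}

\begin{lem}\label{lem:compare}
Fix $\kappa\in(0,1/10)$. Let $n$ be large, $\rho=n^\kappa$ and $K=\rho^2$. With probability at least $1-Ce^{-c\rho}$, we have $|T(\widetilde0,\widetilde y)-T^K(0,y)|\le C\rho^3$ for all $y\in\Lambda_{2n}$.
\end{lem}

We first deduce the theorems from them.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
Let $n=|x|_1$, which we may assume large, and let $\kappa=(1/2-\beta)/50$. With $\rho$ and $K$ as above, $\rho K^{22}n^\beta=n^{1/2-5\kappa}$. The two lemmas give
\begin{equation}\label{eq:two}
\Prb\big(|T(\widetilde0,\widetilde y)-\mu^K(y)|\ge Cn^{1/2-5\kappa}\big)\le Ce^{-c\rho}\qquad\text{for }y\in\{x,2x\}.
\end{equation}
By Theorem \ref{thm:perc}(i) and (ii), $\|T(\widetilde0,\widetilde y)\|_4\le Cn$. So $s(y)=\E T(\widetilde0,\widetilde y)$ is within $Cn^{1/2-5\kappa}$ of $\mu^K(y)$ for both values of $y$, and $|s(2x)-2s(x)|\le C|x|_1^{1/2-5\kappa}$. Applying this to the points $2^jx$, dividing by $2^{j+1}$ and summing, we get $|s(x)-\mu(x)|\le Cn^{1/2-5\kappa}$. We may therefore replace $\mu^K(x)$ by $\mu(x)$ in \eqref{eq:two}. Together with the fourth moment bound, this proves both estimates with $\ep=\kappa/2$.

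For the last assertion it suffices to show that $T(0,\widetilde0)\in L^2$. We may assume that $G([0,m])<1$, since otherwise $\widetilde0=0$. Join the endpoints of each edge $e$ by $2d$ edge-disjoint paths of length at most $9$, and let $Y_e$ be the least of their weights. As in \cite{CD}, $\Prb(Y_e>s)\le(9\Prb(t_e>s/9))^{2d}$, so $Y_e\in L^2$. If $|\widetilde0|_\infty=j\ge1$, then $T(0,\widetilde0)\le\sum_{e\subset\Lambda_j}Y_e$ and $\sC^m$ avoids $\Lambda_{j-1}$. Let $A_{j,e}$ be the event that $\sC^m$ avoids $\Lambda_{j-1}$ once the edges defining $Y_e$ are closed. It contains $\{|\widetilde0|_\infty=j\}$, it is independent of $Y_e$, and its probability is at most $Ce^{-cj}$ by finite energy and Theorem \ref{thm:perc}(i). Hence $\|T(0,\widetilde0)\|_2\le\sum_j\sum_{e\subset\Lambda_j}\|Y_e\ind_{A_{j,e}}\|_2<\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trunc}]
Apply Theorem \ref{thm:kesten} to the weights $\min(t_e,1)$. It gives $a\le\mu^K(\mathbf e_1)\le K$. Let $j=\lceil2K|x|_1/a\rceil$. Since $T^K(0,x)\le K|x|_1$, except with probability $Ce^{-cj}$ this time equals the minimum $T'$ over the self-avoiding paths with at most $j$ edges. Now $T'$ is a concave function of finitely many independent variables in $[0,K]$, and it is $\sqrt j$-Lipschitz for the Euclidean norm. By Talagrand's inequality \cite[Theorem 6.6]{Tal}, it deviates from its median by $s$ with probability at most $4e^{-s^2/4K^2j}$. Only the values $s\le K|x|_1$ matter, so $T^K(0,x)$ has Gaussian tails on the scale $C(K^3|x|_1)^{1/2}$ around its mean. After dividing the weights by $\mu^K(\mathbf e_1)$, Theorem \ref{thm:key} applies with $CK^{3/2}$ in place of $K$.
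\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
Take $m'\ge m$ as in Lemma \ref{lem:avoid}, so that $\sC^m\subset\sC^{m'}$. By that lemma and Theorems \ref{thm:perc} and \ref{thm:kesten}, the following hold with probability at least $1-Ce^{-c\rho}$:
\begin{itemize}
\item $|\widetilde y-y|_\infty\le\rho$ for all $y\in\Lambda_{2n}$;
\item the $T^K$-geodesics between points of $\Lambda_{3n}$ stay in $\Lambda_{n^2}$;
\item any $u,v\in\sC^{m'}\cap\Lambda_{n^2}$ are joined in $\sC^{m'}$ by a path of at most $C(|u-v|_1+\rho)$ edges;
\item every path of edges of finite weight in $\Lambda_{n^2}$ that avoids $\sC^{m'}$ has diameter at most $2\rho$.
\end{itemize}
Consider the part of the $T^K$-geodesic from $\widetilde0$ to $\widetilde y$ between two consecutive visits $u,v$ to $\sC^{m'}$. If it has $j\ge1$ edges with $t_e\ge K$, then $|u-v|_1\le Cj\rho$, and so $T^K(u,v)\le Cj\rho<jK$. This is absurd. Hence $T(\widetilde0,\widetilde y)=T^K(\widetilde0,\widetilde y)$, and the latter is within $2dK\rho$ of $T^K(0,y)$.
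\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

From now on $G$ satisfies the assumptions of Theorem \ref{thm:key}, and the constants $C,c$ depend only on $d$. In particular they do not depend on $\beta\in[0.45,0.5)$ or on the large number $A$, which are both chosen at the end. We extend $T$ to $\R^d\times\R^d$ by $T(u,v)=T([u],[v])$, where $[u]$ is a nearest lattice point. The triangle inequality still holds, and $T(u,v)\le CK(1+\mu(v-u))$. Set
\[r_0=AK^{40},\qquad\Sigma(s)=r_0^{4/5}(s/r_0)^\beta .\]
Note that $\Sigma(1)\ge A^{3/10}K$, and that
\begin{equation}\label{eq:small}
r_0^{4/5}\le\Sigma(r)\le r_0^{-1/5}r\qquad\text{for }r\ge r_0 .
\end{equation}
Our induction hypothesis is the following statement:
\[\Hyp(R):\qquad\|T(u,v)-\mu(v-u)\|_\psi\le\Sigma(s)\quad\text{whenever }1\le s\le R\text{ and }\mu(v-u)\le s .\]
The first lemma starts the induction, and the second improves the tails that it provides.

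\begin{lem}\label{lem:base}
If $s\ge1$ and $\mu(v-u)\le s$, then $\|T(u,v)-\mu(v-u)\|_\psi\le CK^2s^{3/4}$.
\end{lem}

\begin{lem}\label{lem:tail}
Assume $\Hyp(R)$ for some $R\ge r_0$. If $1\le s\le2R$ and $\mu(v-u)\le s$, then
\[\forall t\ge0\qquad\Prb\big(|T(u,v)-\mu(v-u)|\ge t\,\Sigma(s)\big)\le C\exp(-ct^{3/2}).\]
\end{lem}

The gain comes from the next two propositions. We say that $n$ is \emph{$M$-admissible} if $M^{1/2-\beta}\le2$, the number $A$ is large enough in terms of $M$ and $d$, $n\ge Mr_0$, and $\Hyp(100dn)$ holds.

\begin{prop}\label{prop:conc}
Let $\eta\in(0,1)$. The following holds for every integer $M$ large enough in terms of $\eta$ and $d$. Let $n$ be $M$-admissible, let $h\in\cH$, and let $x_0\in\Z^d$ satisfy $\mu(x_0)\le n$ and $(\mu-h)(x_0)\le\Sigma(n)/\eta$. Then there is $x\in\Z^d$ such that
\[\mu(x-x_0)\le\eta n,\qquad\E|T_h(x_0,x)|\le\eta\Sigma(n),\qquad\E|T(0,x)-\E T(0,x)|\le\eta\Sigma(n).\]
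\end{prop}

\begin{prop}\label{prop:mean}
Let $c_1=1/(64d)$ and $\theta\in(0,c_1)$. The following holds for every integer $M$ large enough in terms of $\theta$ and $d$. If $n$ is $M$-admissible, then for every $h\in\cH$ there is $y\in\Z^d$ with $c_1n\le\mu(y)\le n$ and $\E[T_h(0,y)_+]\le\theta\Sigma(n)$.
\end{prop}

We postpone the proofs of these four statements and run the induction.

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $k\ge100d$ be a large number depending only on $d$. Take $M$ from Proposition \ref{prop:mean} with $\theta=1/k$, then $\beta$ with $M^{1/2-\beta}\le2$, and finally $A$ large. For $s\le kMr_0$ we have $K^2s^{3/4}\le A^{-1/20}(kM)^{1/2}\,\Sigma(s)$. So $\Hyp(kMr_0)$ holds by Lemma \ref{lem:base}.

Assume $\Hyp(R)$ for some $R\ge kMr_0$. Then $n=R/k$ is $M$-admissible. By Proposition \ref{prop:mean} and Lemma \ref{lem:dual}, every $x\in\Z^d$ with $\mu(x)\le3R$ satisfies
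\[\E|T(0,x)-\mu(x)|\le C(\theta k+1)\Sigma(n)\le Ck^{-0.45}\,\Sigma(R).\]
Let $R<s\le2R$ and $\mu(v-u)\le s$, and put $X=|T(u,v)-\mu(v-u)|/\Sigma(s)$. Rounding the points changes $X$ by at most $d/\Sigma(s)$, so $\E X\le Ck^{-0.45}$. By Lemma \ref{lem:tail}, $\E[Xe^{2X}]\le C$. Hence
\[\E e^X\le1+\E[Xe^X]\le1+(\E X)^{1/2}\,\E[Xe^{2X}]^{1/2}\le2\]
if $k$ is large enough. This is $\Hyp(2R)$. So $\Hyp(R)$ holds for all $R$, and $\Sigma(s)\le CK^{14}s^\beta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:base}]
Let $n\ge1$ and $h\in\cH$. Apply Lemma \ref{lem:skeleton} with the usual Euclidean norm, $g=h$, $\delta=1$, $L=n$ and $\lambda=1/(K\sqrt n)$. Each cell contains at most one lattice point. By \eqref{eq:apriori}, a step of displacement $y$ has $\phi\le C\exp(-\lambda\E T_h(0,y))$. Since the assumption on the steps must fail, some $y$ with $n\le|y|_2\le n+1$ satisfies $\E T_h(0,y)\le CK\sqrt n\log(2n)$. By \eqref{eq:apriori}, the same bound holds for $\E[T_h(0,y)_+]$.

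Let $x\in\Z^d\setminus\{0\}$ and $n=\mu(x)^{2/3}$. If the above bound is at most $n/(2\sqrt d)$, Lemma \ref{lem:dual} gives $\E|T(0,x)-\mu(x)|\le CK\mu(x)^{2/3}\log(2n)$. Otherwise $\mu(x)^{1/4}\le CK$, and we use $T(0,x)\le dK\mu(x)$. In both cases $\E|T(0,x)-\mu(x)|\le CK^2\mu(x)^{3/4}$, and we conclude with \eqref{eq:apriori}.
\end{proof}

\subsection{A norm adapted to the limit shape}\label{sec:geom}

Fix $h\in\cH$ and $r\ge r_0$, and let $\sigma=\Sigma(r)$. Define
\[N(y)=\frac{(\mu-h)(y)}\sigma+\frac{h(y)}r,\qquad\tau(u,v)=\frac{T_h(u,v)}\sigma+\frac{h(v-u)}r .\]
The function $N$ is subadditive and positively homogeneous, $\tau$ satisfies the triangle inequality, and
\begin{equation}\label{eq:tauN}
\tau(u,v)-N(v-u)=\frac{T(u,v)-\mu(v-u)}\sigma,\qquad\max\Big(\frac\mu r,\frac{\mu-h}{2\sigma}\Big)\le N\le\frac{2\mu}\sigma .
\end{equation}
The convex body $\{N\le1\}$ consists roughly of the displacements of length at most $r$ whose cost exceeds $h$ by at most $\sigma$. By John's theorem there are a centred ellipsoid $\mathcal E$ and a point $w_0$ with $w_0+\mathcal E\subset\{N\le1\}\subset w_0+d\mathcal E$. Let $\|\cdot\|$ be the Euclidean norm with unit ball $\mathcal E/2$, and let $w$ be any vector with $\|w-w_0\|\le1$. Then
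\begin{equation}\label{eq:john}
N(sw+z)\le s\ \text{ if }\|z\|\le s,\qquad\frac{\mu(y)}r\le\|y\|\le4dN(y),\qquad h(w)\ge\frac r{5d}.
\end{equation}
The first inequality is clear. For $\|z\|\le1$ it gives $2\mu(z)\le\mu(w+z)+\mu(w-z)\le2r$. Since $N(0)=0$, we have $\{N\le1\}\subset2d\mathcal E$, which gives $\|y\|\le4dN(y)$. Finally, take $\xi$ with $\mu(\xi)=h(\xi)=1$. Then $N(r\xi)=1$, so $N(w-r\xi/4d)\le1$. On $\{N\le1\}$ we have $-2h\le\mu-h\le2\sigma$, whence $h(w)\ge r/4d-\sigma\ge r/5d$. Note also that the edges have $\|\cdot\|$-length at most $8d/\sigma$.

The next lemma replaces arbitrary endpoints by deterministic ones, at the price of a small shift along $w$. Its lower bound is the step-back argument of \cite{BSS14}.

\begin{lem}\label{lem:cells}
Assume $\Hyp(2r)$ and let $10/r\le\delta\le1$. Let $P,P'$ be sets of diameter at most $\delta/10$, fix $q\in P$ and $q'\in P'$, and put $a^\pm=q\pm\frac25\delta w$ and $b^\pm=q'\mp\frac25\delta w$. There is a variable $Z$ with $\|Z\|_\psi\le C\delta^\beta$ such that, for all $u\in P$ and $v\in P'$,
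\begin{gather*}
\tau(a^-,b^-)-Z\le\tau(u,v)\le\tau(a^+,b^+)+Z,\\
N(b^--a^-)\ge N(v-u+\delta w)-\delta,\qquad N(b^+-a^+)\le N(v-u-\delta w)+\delta .
\end{gather*}
\end{lem}

\begin{proof}
The vectors $(v-u+\delta w)-(b^--a^-)$ and $(b^+-a^+)-(v-u-\delta w)$ are of the form $\frac\delta5w+z$ with $\|z\|\le\delta/5$. The second line thus follows from \eqref{eq:john}. For the first line it suffices to bound the suprema of $\tau(a^-,u)$, $\tau(u,a^+)$, $\tau(b^+,v)$ and $\tau(v,b^-)$. We treat the first one, the others being symmetric.

Let $\rho=\delta/10$. For each $j\ge0$ fix a $2^{-j}\rho$-net of the ball of radius $\rho$ around $q$, with at most $C^j$ points, the first net being $\{q\}$. Let $u_j$ be a point of the $j$th net nearest to $u$, and let $p_j=u_j-2^{2-j}\rho w$. Then $p_0=a^-$, and $N(p_{j+1}-p_j)\le2^{1-j}\rho$ by \eqref{eq:john}. Let $J$ be the first index with $2^{-J}\rho r\le1$. For $j<J$, the pair $(p_j,p_{j+1})$ takes at most $C^{2j+1}$ values as $u$ varies. By \eqref{eq:tauN} and $\Hyp(2r)$,
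\[\Big\|\sup_u|\tau(p_j,p_{j+1})|\Big\|_\psi\le C(j+1)(2^{-j}\rho)^\beta .\]
Finally $\mu(u-p_J)\le C$, so $\tau(p_J,u)\le CK/\sigma\le C\Sigma(1)/\Sigma(r)\le C\rho^\beta$. Summing these bounds ends the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Up to the constants, we may assume that $u=0$, $v=x\in\Z^d\setminus\{0\}$ and $s=\mu(x)\le3R$. Let $k$ be an integer larger than a constant depending on $d$, and let $r=s/k$ and $\sigma=\Sigma(r)$. We prove that
\begin{equation}\label{eq:tailk}
\Prb\big(|T(0,x)-s|\ge Ck\sigma\big)\le Ce^{-k}.
\end{equation}
This is enough, because $k\sigma=k^{1-\beta}\Sigma(s)\le k^{2/3}\Sigma(s)$. By $\Hyp(R)$ and the triangle inequality, $0\le\E T(0,x)-s\le C\Sigma(s)\le Ck\sigma$. If $r<r_0$, then $\sigma^2/r\ge r_0^{3/5}\ge dK^2$ and \eqref{eq:tailk} follows from \eqref{eq:apriori}. We now assume that $r\ge r_0$.

\emph{Lower tail.} Choose $h\in\cH$ with $h(x)=s$, and use the above notation. Let $L$ be a large constant depending on $d$, and take cells of diameter $1/10$. By Lemma \ref{lem:cells} with $\delta=1$, by \eqref{eq:john} and by $\Hyp(R)$, for any two cells at distance at most $L+1$ we have
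\[\tau(u,v)\ge\|v-u\|/4d-C-Y\quad\text{for all $u,v$ in these cells},\qquad\text{with }\|Y\|_\psi\le C\sqrt L .\]
Apply Lemma \ref{lem:skeleton} with $g=(1-\sigma/r)h$, so that $T(u,v)-g(v-u)=\sigma\tau(u,v)$, and with $\lambda=c/(\sigma\sqrt L)$. The steps have $\phi\le Ce^{-c\sqrt L}$, which is small enough for $L$ large, and $B\le C$. We obtain $\E e^{-c\tau(0,x)}\le C$. Since $\tau(0,x)=k+(T(0,x)-s)/\sigma$, the lower tail in \eqref{eq:tailk} follows.

\emph{Upper tail.} Let $p_j=jx/k$, and let $T_j\le CKr$ be the travel time from $p_j$ to $p_{j+1}$ using only the edges within $\mu$-distance $4r$ of $p_j$. If $T_j\ne T(p_j,p_{j+1})$, then either $T(p_j,p_{j+1})\ge2r$, or $T(p_j,y)\le2r$ for some $y\in\Z^d$ with $3r\le\mu(y-p_j)\le4r$. By \eqref{eq:apriori}, this has probability at most $Cr^de^{-cr/K^2}$. Using \eqref{eq:small}, we get
\[\E e^{(T_j-r)/\sigma}\le2+Cr^de^{CKr/\sigma-cr/K^2}\le3 .\]
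The $T_j$ with $j$ in a given class modulo $9$ are independent, and $T(0,x)\le\sum_{j<k}T_j$. Markov's inequality in each class gives the upper tail.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}, assuming Proposition \ref{prop:conc}]
Suppose that the conclusion fails for some $h$. We use the above notation with $r=n/3$, so that $\Sigma(n)/2\le\sigma\le\Sigma(n)$. We first show that, for any $\lambda>0$, if $M$ is large in terms of $\lambda$, then
\begin{equation}\label{eq:claim}
\E\exp\big(2\lambda(\theta-Y)\big)\le2,\qquad Y=T_h(0,x_0)/\sigma,
\end{equation}
for all $x_0\in\Z^d$ with $1/2\le\|x_0\|\le2$. Such a point has $\mu(x_0)\le2n/3$. We have $Y\ge(\mu-h)(x_0)/\sigma-\zeta$, where $\zeta=|T(0,x_0)-\mu(x_0)|/\sigma$. By Lemma \ref{lem:tail}, all the exponential moments of $\zeta$ are bounded. Let $\eta$ be small in terms of $\lambda$ and $d$. If $(\mu-h)(x_0)>\Sigma(n)/\eta$, then \eqref{eq:claim} is immediate.

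Otherwise let $x$ be given by Proposition \ref{prop:conc}. Then $\mu(x)\le n$ and $(\mu-h)(x-x_0)\le\E T_h(x_0,x)\le2\eta\sigma$. So $N(x-x_0)\le5\eta$, $\|x\|\ge1/4$ and $N(x)\ge4c_1$. If $\mu(x)<c_1n$, then
\[\E T_h(0,x)\ge(\mu-h)(x)\ge(N(x)-3c_1)\sigma\ge\theta\sigma .\]
If $\mu(x)\ge c_1n$, our assumption gives $\E[T_h(0,x)_+]>\theta\sigma$, and so $\E T_h(0,x)\ge(\theta-2\eta)\sigma$ by the concentration of $T(0,x)$. In both cases the inequality $T_h(0,x_0)\ge T_h(0,x)-T_h(x_0,x)$ yields $\E(\theta-Y)_+\le6\eta$. Since $(\theta-Y)_+\le1+\zeta$, the Cauchy--Schwarz inequality bounds the left side of \eqref{eq:claim} by $1+C(\lambda)\sqrt\eta$. This proves \eqref{eq:claim}.

Now let $\delta$ be small in terms of $\theta$ and $d$, and let $\lambda=c\delta^{-0.45}$. Consider Lemma \ref{lem:skeleton} with $g=h$, $L=1$, cells of diameter $\delta/10$, and $\lambda/\sigma$ in place of $\lambda$. For a step $(P,P')$, Lemma \ref{lem:cells} gives
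\[\inf_{u\in P,\,v\in P'}T_h(u,v)/\sigma\ge T_h([a^-],[b^-])/\sigma-Z-C\delta,\]
where $\E e^{2\lambda Z}\le2$ and $1/2\le\|[b^-]-[a^-]\|\le2$. By \eqref{eq:claim} and the Cauchy--Schwarz inequality, $\phi(P,P')\le Ce^{-\lambda\theta}$. For small $\delta$ this is less than $(\delta/10C_0)^d$, which contradicts Lemma \ref{lem:skeleton}.
\end{proof}

\subsection{Upper bounding the influence of a slab}

It remains to prove Proposition \ref{prop:conc}. We place ourselves under its assumptions and use the notation of Section \ref{sec:geom} with $r=n/M$. Set
\[\delta=M^{-100d},\qquad\ell=(\log M)^{2/3},\qquad\Gamma=\log\log M,\qquad M'=\sqrt M\log M .\]
Throughout, $M$ is large in terms of $\eta$ and $d$. By \eqref{eq:small}, we may assume that $1/\sigma$ and $\sigma/r$ are at most $\delta^2$. In particular we can choose $w$ so that $\delta w\in\Z^d$. Admissibility gives $\sigma\sqrt M\le2\Sigma(n)$.

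\medskip
\textbf{Choice of the endpoint.} As in Ekeland's variational principle, let $t\in\{\delta,2\delta,\dots\}$ minimize
\[\E T_h(0,x_0+tw)/\sigma+\Gamma t,\]
and put $x=x_0+tw$ and $f=\tau(0,x)$. The first term is nonnegative, and it is at most $C\sqrt M/\eta$ at $t=\delta$. Hence $t=o(\sqrt M)$. It follows that $\mu(x-x_0)\le tr\le\eta n$ and $\E|T_h(x_0,x)|\le C\sigma(1+t)\le\eta\Sigma(n)$. These are the first two conclusions of Proposition \ref{prop:conc}, and the third will follow from
\begin{equation}\label{eq:goal}
\E|f-\E f|=o(\sqrt M).
\end{equation}
Since $h(w)\ge0$, the minimality of $t$ gives
\begin{equation}\label{eq:ekeland}
\E\,\tau(0,x+sw)\ge\E f-\Gamma s\qquad\text{for all }s\in\{\delta,2\delta,\dots\}.
\end{equation}
We also note that $N(x_0)\le h(x_0)/r+\sqrt M/\eta$. So $\|x\|\le5dM$, and $\|\tau(0,x+sw)\|_8\le CM$ for $0\le s\le3$.

\medskip
\textbf{A good event.} Let $\cB=\{y:\|y\|\le40dM\}$ and $\err(y)=C_2\ell\,(\mu(y)/r)^\beta+\delta^{1/3}$, where $C_2$ is a large constant depending on $d$. Let $\cG$ be the event that, for all $u,v\in\cB$,
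\begin{equation}\label{eq:good}
N(v-u+\delta w)-\err(v-u)\le\tau(u,v)\le N(v-u-\delta w)+\err(v-u).
\end{equation}
We claim that $\Prb(\cG^c)\le\delta$. Cover $\cB$ by at most $M^C$ cells of diameter $\delta/10$, and apply Lemma \ref{lem:cells} to each pair. Except with probability $\delta/2$, all the variables $Z$ are at most $C\delta^\beta\log M$. By Lemma \ref{lem:tail}, except with probability $\delta/2$, all the pairs $(a,b)=(a^\pm,b^\pm)$ satisfy $|\tau(a,b)-N(b-a)|\le C\ell(\delta+\mu(b-a)/r)^\beta$. Since $\mu(b-a)\le\mu(v-u)+C\delta r$, the claim follows.

In \eqref{eq:good} we always have $\err\le M'$. By \eqref{eq:john} and $N\ge h/r$, on $\cG$ all $u,v\in\cB$ satisfy
\begin{equation}\label{eq:lower}
\tau(u,v)\ge\|v-u\|/4d-1-\err(v-u),\qquad\tau(u,v)\ge\max(0,h(v-u)/r)-M' .
\end{equation}
Let $\gamma$ be the geodesic from $0$ to $x$.

\begin{lem}\label{lem:geo}
On $\cG$ the following hold.
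\begin{enumerate}
\item[(i)] Let $\pi$ be a geodesic between lattice points $p,q\in\cB$ with $\|p\|\le20dM$ and $\tau(p,q)\le3M$. Then $\pi$ stays within distance $13dM$ of $p$, and $\mu(v-u)\le h(v-u)+3\delta r$ whenever $u$ precedes $v$ on $\pi$. This applies to $\gamma$.
\item[(ii)] If $u$ precedes $v$ on $\gamma$, then $\tau(u,v)\le h(v-u)/r+4M'$. For $\ell^3\le L\le M'$, the part of $\gamma$ from $u$ to $v$ has at most $C(h(v-u)/r+M')/L$ $L$-pieces. In particular $\gamma$ has at most $CM/L$ of them.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\tau$ is additive along geodesics. If $v\in\cB$ lies on $\pi$, then \eqref{eq:lower} gives $\|v-p\|/4d\le3M+2M'+1$. So $\pi$ stays within $13dM$ of $p$, and in particular it cannot leave $\cB$. If $u$ precedes $v$, then $\tau(u,v)\le3M+2M'$, so $N(v-u+\delta w)\le4M$. By \eqref{eq:tauN}, $(\mu-h)(v-u+\delta w)\le8M\sigma\le\delta r$. Since $\mu(\delta w)\le\delta r$, we get $(\mu-h)(v-u)\le3\delta r$.

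By \eqref{eq:good}, $f\le N(x_0)+t+M'\le h(x)/r+2M'\le3M$, so (i) applies to $\gamma$. Subtracting the lower bounds \eqref{eq:lower} for $\tau(0,u)$ and $\tau(v,x)$ gives the first claim of (ii). On an $L$-piece the error is at most $C\ell\sqrt L\le CL^{5/6}$. So each complete piece has $\tau\ge L/5d$, the last piece has $\tau\ge-L$, and the count follows.
\end{proof}

\textbf{Opening a gap.} The \emph{level} of an edge is the value of $h$ at its midpoint. It is within $1/2$ of the values at its endpoints. Let $\omega=(t_e)$ be the environment, let $a\le b$, and let $z\in\Z^d$ with $h(z)>0$. We call $\omega^*$ an \emph{$(a,b,z)$-modification} of $\omega$ if
\[\omega^*_e=\omega_e\ \text{ for $e$ of level less than $a$},\qquad\omega^*_{e+z}=\omega_e\ \text{ for $e$ of level at least $b$}.\]
The remaining edges, of level in $[a,b+h(z))$, form the \emph{gap}. If their weights are taken from an independent environment, then $\omega^*$ has the law of $\omega$. We mark with a star the objects defined from $\omega^*$, and we put $f^*=\tau^*(0,x+z)$.

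Let $u$ be the end of the longest initial segment of $\gamma$ whose edges have level less than $a$. Let $v$ be the start of the longest final segment whose edges have level at least $b$. Then $u$ precedes or equals $v$, and $h(v-u)\le b-a+1$. Using the first segment and the translate of the second, we get
\begin{equation}\label{eq:surgery}
f^*\le f-\tau(u,v)+\tau^*(u,v+z).
\end{equation}
On $\cG$, Lemma \ref{lem:geo} gives $\mu(v-u)\le b-a+4\delta r$. When $z=2\delta w$, the bounds \eqref{eq:good} for $\tau(u,v)$ and for $\tau^*(u,v+z)$ contain the same term $N(v-u+\delta w)$, which cancels. Thus
\begin{equation}\label{eq:thin}
f^*\le f+C\ell\Big(\frac{b-a}r\Big)^\beta+C\delta^{1/3}\qquad\text{on $\cG\cap\cG^*$, if $z=2\delta w$}.
\end{equation}

For a set $S$ of edges, let $p(S)$ be the probability that $\cG$ holds and $\gamma$ uses an edge of $S$.

\begin{lem}\label{lem:infl}
Let $L\ge1$ and $q\in\{1,2,4\}$. If the levels of the edges of $S$ lie in an interval of length $Lr$, or if $p(S)=0$, then
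\[\|\Delta_Sf\|_q\le C\ell\sqrt L\,p(S)^{1/q}+CM^{-3d}.\]
\end{lem}

\begin{proof}
First let $\omega^*$ be a $(b,b,2\delta w)$-modification of $\omega$ with an independently filled gap. By \eqref{eq:thin} and the moment bounds, $\E(f^*-f)_+\le C\delta^{1/3}$. By \eqref{eq:ekeland}, $\E(f-f^*)\le2\Gamma\delta$. Hence $\E|f-f^*|\le C\delta^{1/3}$, and
\begin{equation}\label{eq:reverse}
\Prb(f>f^*+1)\le C\delta^{1/3}.
\end{equation}
Suppose now that the levels of $S$ lie in $[a,b)$ with $b-a\le2Lr$. Let $\omega^*$ be a $(b,b,2\delta w)$-modification of $\omega^S$ with an independently filled gap. It is also an $(a,b,2\delta w)$-modification of $\omega$. By \eqref{eq:reverse} for $\omega^S$ and \eqref{eq:thin} for $\omega$,
\[f(\omega^S)\le f^*+1\le f(\omega)+C\ell\sqrt L\]
except with probability $C\delta^{1/3}$. Moreover $f(\omega^S)\le f(\omega)$ whenever $\gamma$ avoids $S$. Since $\|f\|_8\le CM$, the exceptional event and $\cG^c$ contribute at most $CM\delta^{1/24}\le CM^{-3d}$ to the $L^q$ norm in \eqref{eq:resample}. This proves the lemma in the first case. If $p(S)=0$, only $\cG^c$ contributes.
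\end{proof}

A \emph{slab} is the set of the edges with level in an interval $[a,a+r)$.

\begin{lem}\label{lem:sum}
Let $(S_i)$ be a family of at most $CM$ consecutive slabs. Then $\sum_i\|\Delta_{S_i}f\|_1\le CM\Gamma$.
\end{lem}

\begin{proof}
Let $[a_i,a_i+r)$ be the levels of $S_i$, and let $I$ be the set of the indices for which this interval lies in $[0,h(x)]$. Then $|I|\le2M$. On $\cG$, we have $-3\delta r\le h\le h(x)+3\delta r$ along $\gamma$. So $p(S_i)=0$ for all but four indices outside $I$, and by Lemma \ref{lem:infl} the indices outside $I$ contribute at most $C\ell$.

\emph{Step 1: one slab.} Let $i\in I$, and let $\omega^*$ be the $(a_i,a_i+r,3w)$-modification of $\omega$ whose gap is filled from an independent environment $\omega'$. The variable $f^*$ does not depend on the weights of $\omega$ in $S_i$. With \eqref{eq:ekeland}, this gives
\begin{equation}\label{eq:L1}
\|\Delta_{S_i}f\|_1\le2\|f-f^*\|_1\le4\E(f^*-f)_++6\Gamma .
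\end{equation}
Let $u=u_i$ and $v=v_i$ be the vertices in \eqref{eq:surgery}. As $i\in I$, we have $h(u)\ge a_i-1$ and $h(v)\le a_i+r+1$. Put
\[\bar u=u+w/M,\qquad\bar v=v+3w-w/M .\]
These are lattice points determined by $\omega$. We work on $\cG\cap\cG^*\cap\cG'$, where primes refer to $\omega'$. By \eqref{eq:good}, $\tau^*(u,\bar u)\le1$ and $\tau^*(\bar v,v+3w)\le1$. By \eqref{eq:good} and Lemma \ref{lem:geo}(ii),
\[\tau'(\bar u,\bar v)\le N(v-u+\delta w)+3+M'\le\tau(u,v)+3+2M'\le3M .\]
So Lemma \ref{lem:geo}(i) applies to the geodesic from $\bar u$ to $\bar v$ in $\omega'$, and $h(\bar u)-3\delta r\le h\le h(\bar v)+3\delta r$ along it. Since $h(w/M)\ge r/(5dM)$, this geodesic stays in the gap. Thus $\tau^*(\bar u,\bar v)\le\tau'(\bar u,\bar v)$. As $N(\bar v-\bar u)\le N(v-u+w)+2$, we deduce from \eqref{eq:surgery} that
\[f^*-f\le4+|\tau'(\bar u,\bar v)-N(\bar v-\bar u)|+X_i,\qquad X_i=\big(N(v_i-u_i+w)-\tau(u_i,v_i)\big)_+ .\]
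On $\cG$ we have $\mu(\bar v-\bar u)\le5r$. Since $\omega'$ is independent of $\omega$, the induction hypothesis bounds the conditional mean of the middle term by $C$. The complement of the three good events contributes at most $CM\sqrt\delta$. By \eqref{eq:L1},
\[\|\Delta_{S_i}f\|_1\le C\Gamma+4\E[X_i\ind_{\cG}].\]

\emph{Step 2: summing along the geodesic.} It remains to show that $\E[\ind_{\cG}\sum_{i\in I}X_i]\le CM\Gamma$. We treat the even indices, the odd ones being identical. On $\cG$, the parts of $\gamma$ from $u_i$ to $v_i$, for even $i$, are edge-disjoint. Indeed, an overlap would force $h$ to decrease by $r-1$ along $\gamma$, contradicting Lemma \ref{lem:geo}(i).

Tile $\R^d$ by cells of diameter $1/10$. The points $u_i$ appear in order along $\gamma$, which has at most $CM/\ell^3$ $\ell^3$-pieces. So the polygonal line through $0$ and the $u_i$ has length at most $CM\ell^3$, and the same holds for the $v_i$. On $\cG$, the sequence $(P_i,P_i')_{i\in I}$ of the cells of $(u_i,v_i)$ therefore belongs to a deterministic set of cardinality at most $(C\ell^3)^{4dM}\le e^{CM\Gamma}$. We may also require that each pair $P_i,P'_i$ be at $\mu$-distance at most $2r$. For such a pair, Lemma \ref{lem:cells} with $\delta=1$ and the induction hypothesis give
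\[\E\exp\Big(c\sup_{u\in P_i,\,v\in P'_i}\big(N(v-u+w)-\tau(u,v)\big)\Big)\le2 .\]
We sum over the sequences of cells and over the possible sets $\{i:X_i>0\}$, and we apply Lemma \ref{lem:BK} to each term. This yields
\[\E\Big[\ind_{\cG}\exp\Big(c\sum_{i\in I\text{ even}}X_i\Big)\Big]\le e^{CM\Gamma}\,4^{2M},\]
and Jensen's inequality concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:conc}}

We prove \eqref{eq:goal} with the averaging trick of \cite{BKS}. Let
\[L=M^{1/20},\qquad L_1=\lceil M^{2/5}\rceil,\qquad\cZ=\{z\in\Z^d:\|z\|\le L_1\},\]
and define
\[f_z=\tau(z,x+z),\qquad F=\frac1{|\cZ|}\sum_{z\in\cZ}f_z .\]

\emph{Step 1: $F$ is close to $f$.} Let $y=L_1w$ and $\hat f=\tau(-y,x+y)$. For $z\in\cZ$ we have
\[\hat f-f_z\le\tau(-y,z)+\tau(x+z,x+y).\]
By \eqref{eq:john}, $N(y\pm z)\le L_1$, so the induction hypothesis gives $\E(\hat f-f_z)_+\le CL_1$. By stationarity and \eqref{eq:ekeland}, $\E(f_z-\hat f)\le2\Gamma L_1$. Hence $\E|\hat f-f_z|\le C\Gamma L_1$ for all $z\in\cZ$, including $z=0$, and
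\[\E|f-F|\le C\Gamma L_1=o(\sqrt M).\]
Since $\E F=\E f$, it suffices to prove that $\Var(F)=o(M)$. By stationarity, for every set $S$ of edges,
\begin{equation}\label{eq:avg}
\|\Delta_SF\|_q\le\frac1{|\cZ|}\sum_{z\in\cZ}\|\Delta_{S-z}f\|_q .
\end{equation}

\emph{Step 2: slabs.} Let $\mathcal S$ be a family of at most $CM$ consecutive slabs covering the edges whose midpoint is in $\cB$. By \eqref{eq:avg} and Lemmas \ref{lem:infl} and \ref{lem:sum},
\[\max_{S\in\mathcal S}\|\Delta_SF\|_4\le C\ell,\qquad\sum_{S\in\mathcal S}\|\Delta_SF\|_1\le CM\Gamma .\]
The inequality $\|X\|_2^2\le\|X\|_1^{2/3}\|X\|_4^{4/3}$ and H\"older's inequality for the sum then give
\begin{equation}\label{eq:slabs}
\sum_{S\in\mathcal S}\Big(\|\Delta_SF\|_2^2+\ell^{-4}\|\Delta_SF\|_4^4\Big)\le CM\Gamma^{2/3}\ell^{4/3}.
\end{equation}

\emph{Step 3: blocks.} Tile $\R^d$ by cells of diameter $L$, and assign each edge to the cell of its midpoint. Let $\mathcal Q$ be the family of the resulting sets of edges for the cells that meet $\cB$. There are at most $CM^d$ of them, and the levels in each one span at most $Lr$. An $L$-piece meets a bounded number of cells. By Lemma \ref{lem:geo}(ii), $\sum_Qp(Q-z)\le CM/L$ for every $z$. So \eqref{eq:avg} and Lemma \ref{lem:infl} give
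\begin{equation}\label{eq:blocks1}
\sum_{Q\in\mathcal Q}\|\Delta_QF\|_1\le C\ell M/\sqrt L .
\end{equation}

Now fix $Q$. All the sets $Q-z$, $z\in\cZ$, lie in a ball of radius $CL_1$. On $\cG$, the part of $\gamma$ between its first and last visits to this ball has at most $CM'/L$ $L$-pieces, by Lemma \ref{lem:geo}(ii). The $z$ for which $Q-z$ meets a given piece lie in a ball of radius $CL$. The edges are very short in the norm $\|\cdot\|$, so lattice point counts are comparable to volumes, and these $z$ form a fraction at most $C(L/L_1)^d$ of $\cZ$. Since $d\ge2$,
\[\frac1{|\cZ|}\sum_{z\in\cZ}p(Q-z)\le\frac{CM'L}{L_1^2}\le CM^{-1/4}\log M\le\frac1L .\]
By \eqref{eq:avg}, Lemma \ref{lem:infl} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:blocks2}
\max_{Q\in\mathcal Q}\|\Delta_QF\|_2\le C\ell .
\end{equation}

\emph{Step 4: conclusion.} Let $O$ be the set of the edges whose midpoint is outside $\cB$. By Lemma \ref{lem:geo}(i), $p(O-z)=0$ for all $z\in\cZ$, so $\|\Delta_OF\|_2\le1$. The function $F_0=\E_OF$ depends on finitely many weights, and $\Var(F)\le\Var(F_0)+1$. Moreover $\Delta_{S\setminus O}F_0=\E_O\Delta_SF$ for every $S$, so $F_0$ also satisfies \eqref{eq:slabs}, \eqref{eq:blocks1} and \eqref{eq:blocks2}. We apply Lemma \ref{lem:twoscale} to $F_0$, with the partitions induced by $\mathcal S$ and $\mathcal Q$, with $\alpha=\ell^2$ and with $\lambda=\sqrt L$. We obtain
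\[\Var(F)\le1+\frac{CM\Gamma^{2/3}\ell^{4/3}}{\log M}+\frac{CM\ell^3}{L^{1/4}}\le CM\,\frac{(\log\log M)^{2/3}}{(\log M)^{1/9}} .\]
This proves \eqref{eq:goal}. Since $T(0,x)-\E T(0,x)=\sigma(f-\E f)$ and $\sigma\sqrt M\le2\Sigma(n)$, the last conclusion of Proposition \ref{prop:conc} holds for $M$ large. The proofs of Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:key} are complete. \qed

\end{document}
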